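\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{Prop}[theo]{Proposition}
\newtheorem{Coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{Def}[theo]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
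\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\type}{type}

\title{Noncrossed products of prime exponent obtained by transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 16K20; Secondary: 16K50, 16W60, 14C15}

\begin{document}

\begin{abstract}
In this paper, we study the transfer (corestriction) of a generic abelian crossed product along a cyclic field extension. For every prime $p$ we obtain division algebras of exponent $p$ which are not crossed products, in every degree $p^m$ with $m\geq 4$ if $p$ is odd and with $m\geq 6$ if $p=2$. We also show that a division algebra of exponent $p$ can be indecomposable and not a crossed product, and yet become a decomposable abelian crossed product over an extension of degree prime to $p$. It follows that the converse of Karpenko's indecomposability criterion is false.
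\end{abstract}

\maketitle

\section{Introduction}
A central division algebra is a \emph{crossed product} if it has a maximal subfield which is Galois over the centre. For about forty years all known division algebras were of this kind, until Amitsur \cite{Am72} found the first noncrossed products. His examples have exponent equal to their degree. Saltman \cite{Sa78} gave examples of smaller exponent, and Rowen \cite{Ro81} gave one of degree $8$ and exponent $4$. Other constructions are due to Jacob and Wadsworth \cite{JW86} and to Brussel \cite{Br95}. We refer to \cite{ABGV11} for a survey.

The case of prime exponent $p$ is of particular interest. For $p=2$ it concerns exactly the noncommutative division algebras with an involution of the first kind, and these are crossed products in degrees at most $8$ by theorems of Albert \cite{Al39} and Rowen \cite{Ro78}. Amitsur's method compares two totally ramified specializations which force incompatible Galois groups. It is not available in exponent $p$, because a tame totally ramified algebra of exponent $p$ is always a product of symbols of degree $p$. To my knowledge, the existence of a noncrossed product of exponent $p$ has not been established for any prime $p$. In Theorem \ref{thm:alldegrees} we prove the following.

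\begin{theo}\label{thm:A}
Let $p$ be a prime and let $k$ be an algebraically closed field of characteristic different from $p$. Let $m\geq 4$ if $p$ is odd, and let $m\geq 6$ if $p=2$. Then, over some finitely generated extension of $k$, there is a central division algebra of degree $p^m$ and exponent $p$ which is not a crossed product.
\end{theo}

In particular, there is a division algebra of degree $64$ with an involution of the first kind which is not a crossed product. Our method says nothing about the smaller degrees, or about characteristic $p$.

A closely related problem is the behaviour of such structural properties under field extensions of degree prime to $p$, which preserve both the index and the exponent. A division algebra is \emph{indecomposable} if it is not a tensor product of two central algebras of smaller degree. Indecomposable algebras of prime exponent and composite degree were constructed by Amitsur, Rowen and Tignol \cite{ART79} for $p=2$ and by Tignol \cite{Ti87} for odd $p$. Karpenko \cite{Ka95}, \cite{Ka98} detected the indecomposability of generic algebras of prime exponent by torsion in the second Chow group of the Severi--Brauer variety; see also Barry \cite{Ba14} for degree $8$. This obstruction survives every extension of degree prime to $p$. On the other hand, Brussel \cite{Br96} found indecomposable algebras of higher exponent which decompose over such an extension. We show that in prime exponent, and in the presence of all roots of unity, neither decomposability nor the crossed product property descends along extensions of degree prime to $p$. The following result combines Theorems \ref{thm:transfer}, \ref{thm:galois} and \ref{thm:indec}.

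\begin{theo}\label{thm:B}
Let $p$ and $k$ be as above. Let $r\geq 2$ if $p$ is odd, let $r\geq 3$ if $p=2$, and let $n\geq 2$. Then, there are a finitely generated extension $F$ of $k$, a cyclic extension $L/F$ of degree $n$, and a central division $F$-algebra $A$ of degree $p^{rn}$ and exponent $p$ with the following properties.
\begin{enumerate}
\item Every subfield of $A$ which is Galois over $F$ has degree at most $p^r$.
\item The algebra $A$ is indecomposable.
\item The algebra $A_L$ is a division algebra, and it is a tensor product of $n$ crossed products with group $(\Z/p)^r$.
\end{enumerate}
\end{theo}

One may take $L/F$ quadratic for odd $p$ and cubic for $p=2$. As an application we obtain the following (cf.\ Corollary \ref{cor:chow}).

\begin{theo}
For every prime $p$, there is an indecomposable division algebra $A$ of exponent $p$ and of degree greater than $p$ such that $\CH^2(\SB(A))$ is torsion free.
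\end{theo}

The algebra $A$ is the transfer from $L$ to $F$ of a generic abelian crossed product. The algebra $A_L$ is the ring of fractions of a twisted Laurent polynomial ring in $n$ blocks of variables, and $\Gal(L/F)$ permutes the blocks. Taking leading terms for an ordering of the monomials, we attach a subset of $\{1,\dots,n\}$ to every element of $A_L$ with central $p$-th power, and also to every tensor factor of $A_L$. No ordering of the monomials is Galois invariant. The main point is that these subsets do not depend on the ordering, which we prove by crossing one wall at a time. For an object defined over $F$ the subset is therefore Galois stable, so it is empty or everything.

The study of leading terms of elements with central $p$-th power in abelian crossed products goes back to Amitsur and Saltman \cite{AS78}. It was developed by McKinnie \cite{McK08}, who also combined it with Karpenko's results. The graded techniques of Section \ref{sec:val} are standard, cf.\ \cite{TW15}. The only deep input is Karpenko's theorem, which we recall as Theorem \ref{thm:karpenko}.

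\section{Notations and prerequisites}
Throughout, $p$ is a prime, $k$ is an algebraically closed field of characteristic different from $p$, and $\zeta\in k$ is a primitive $p$-th root of unity. All fields contain $k$, and all valuations are trivial on $k$. We fix an integer $r$, with $r\geq 2$ if $p$ is odd and $r\geq 3$ if $p=2$.

\subsection{Notations on valuations}\label{sec:val}
Let $D$ be a central division algebra of $p$-power degree over a field $L$, and let $\nu$ be a valuation on $D$ with values in a totally ordered abelian group.
\begin{itemize}
\item[-] $\gr D$ is the associated graded ring. Its nonzero homogeneous elements are invertible, and its component of degree zero is the residue division ring.
\item[-] $\tilde x\in\gr D$ is the homogeneous element defined by $x\in D^\times$.
\item[-] $\gr C\subseteq\gr D$ is the graded ring of a division subring $C\supseteq L$.
\item[-] $\nu$ is called \emph{defectless} if $[\gr D:\gr L]=[D:L]$.
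\end{itemize}
One always has $[\gr C:\gr L]\leq [C:L]$ and $[\gr D:\gr C]\leq [D:C]$. If $\nu$ is defectless, both are therefore equalities.

\begin{lem}\label{lem:grtensor}
Suppose that $\nu$ is defectless and that $D=C\otimes_L C'$. Then $\gr C$ and $\gr C'$ have centre $\gr L$, and $\gr D=\gr C\otimes_{\gr L}\gr C'$.
\end{lem}
\begin{proof}
Let $x\in C^\times$ be such that $\tilde x$ is central in $\gr C$. By Wedderburn's factorization theorem, $\Trd_C(x)$ is a sum of $\deg C$ conjugates of $x$ in $C$. Each of them has image $\tilde x$ in $\gr C$. Since $\deg C$ is invertible in $k$, we get $\tilde x\in\gr L$. Thus $\gr C$ has centre $\gr L$, and so does $\gr C'$. Both become central division algebras over $\Frac(\gr L)$, where their tensor product is simple. Hence the multiplication map $\gr C\otimes_{\gr L}\gr C'\to\gr D$ is injective. It is a map of graded vector spaces of the same dimension over the graded field $\gr L$, so it is bijective.
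\end{proof}

\begin{lem}\label{lem:faithful}
Let $P\subseteq D$ be a subfield which is Galois over $L$. Then $\Gal(P/L)$ preserves $\nu$ and acts faithfully on $\gr P$.
\end{lem}
\begin{proof}
The first assertion follows from the Skolem--Noether theorem. Let $Q$ be the kernel of the action on $\gr P$, which is a $p$-group. For $x\in P^\times$, the sum $\sum_{g\in Q}g(x)$ has image $|Q|\tilde x\neq 0$. So the trace from $P$ to $P^Q$ is injective, and $Q$ is trivial.
\end{proof}

\begin{lem}\label{lem:lowest}
Let $S$ be a $k$-algebra graded by a totally ordered abelian group, in which all nonzero homogeneous elements are invertible, and let $Z$ be its centre. Let $f\in S$ be nonzero with $f^p\in Z$. If the lowest term of $f$ lies in $Z$, then $f\in Z$.
\end{lem}
\begin{proof}
Note that $Z$ is a graded subring. Let $z$ be the lowest term of $f$. Suppose that $f\notin Z$, and let $u$ be the first term of $f$ outside $Z$. Write $f=f_0+f_1$, where $f_0\in Z$ is the sum of the terms preceding $u$. The element
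\[f^p-f_0^p=\sum_{j=1}^p\binom pj f_0^{p-j}f_1^j\]
lies in $Z$ and has lowest term $pz^{p-1}u$. Hence $u\in Z$, a contradiction.
\end{proof}

\subsection{Twisted Laurent polynomial rings}\label{sec:laurent}
Let $M/E$ be a Galois extension with group $(\Z/p)^s$, and let $c$ be a normalized $2$-cocycle with values in $M^\times$. For $\lambda\in\Z^s$ we write $\bar\lambda$ for its class in $(\Z/p)^s$. We define a ring
\[R(M,c):=\bigoplus_{\lambda\in\Z^s}Me_\lambda,\qquad e_\lambda m=\bar\lambda(m)e_\lambda,\qquad e_\lambda e_\mu=c(\bar\lambda,\bar\mu)e_{\lambda+\mu}.\]
It is a domain, and its centre is $E[t_1^{\pm1},\dots,t_s^{\pm1}]$, where $t^\lambda:=e_{p\lambda}$. Its ring of central fractions $D(M,c)$ is a division algebra of degree $p^s$ over $E(t)=E(t_1,\dots,t_s)$. More precisely, $D(M,c)$ is the crossed product of $M(t)/E(t)$ with cocycle $c\tau$, where $\tau$ takes values in the monomials $t^\lambda$ and represents the extension $0\to p\Z^s\to\Z^s\to(\Z/p)^s\to0$. The class of $\tau$ is killed by $p$.

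\subsection{A generic abelian crossed product of exponent $p$}
We will use the following results of Karpenko, see \cite[Propositions 5.1 and 5.3, Corollary 5.4]{Ka98}.

\begin{theo}[Karpenko]\label{thm:karpenko}
\textnormal{(1)} Let $D_0$ be a central division algebra of degree and exponent $p^r$, and let $K$ be the function field of $\SB(D_0^{\otimes p})$. Then $(D_0)_K$ is an indecomposable division algebra of exponent $p$.

\noindent\textnormal{(2)} If a division algebra $D$ of prime exponent is a tensor product of two algebras of smaller degree, then $\CH^2(\SB(D))$ is torsion free.
\end{theo}

Put $G:=(\Z/p)^r$, with standard basis $\sigma_1,\dots,\sigma_r$. For $d\geq r$, let $G$ act on the iterated Laurent series field $k((x_1))\cdots((x_d))$ in such a way that $\sigma_l$ multiplies $x_l$ by $\zeta$ and fixes the other variables. The \emph{leading term} of an iterated Laurent series is its term of smallest value for the usual lexicographic valuation.

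\begin{Prop}\label{prop:block}
There are a finitely generated extension $E$ of $k$, a Galois extension $M/E$ with group $G$, and a normalized $2$-cocycle $c:G\times G\to M^\times$ with the following properties.
\begin{enumerate}
\item The division algebra $B:=D(M,c)$ has exponent $p$ and is indecomposable.
\item For some $d\geq r$, the field $M$ embeds $G$-equivariantly over $k$ in $k((x_1))\cdots((x_d))$. The image contains $x_1,\dots,x_d$, and every value of $c$ has leading term $1$.
\end{enumerate}
\end{Prop}
\begin{proof}
We start from the usual lattice model of a generic crossed product (cf.\ \cite{Sa99}). Let $M_*=k(x_1,\dots,x_r)$ and $E_*=M_*^G$. Let $\fa$ be the kernel of the map $\Z[G]^r\to\Z[G]$ which sends the $l$-th basis vector to $\sigma_l-1$. The image of this map is the augmentation ideal, so $H^2(G,\fa)\cong\hat H^0(G,\Z)=\Z/p^r$. Let $c$ be a normalized cocycle representing a generator. Consider the torus $T=\Spec M_*[\fa]^G$ over $E_*$, and the Azumaya algebra $\mathcal A$ on $T$ given by the crossed product of $M_*[\fa]$ with cocycle $c$.

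We have $M_*[\fa]^\times=M_*^\times\times\fa$. The quotient $M_*(\fa)^\times/M_*[\fa]^\times$ is a permutation module, so its $H^1$ vanishes. It follows that $H^2(G,\fa)$ injects into $H^2(G,M_*(\fa)^\times)$. Hence the generic fibre of $\mathcal A$ has exponent $p^r$. Put $D_0=D(M_*(\fa),c)$. Since $p[\tau]=0$, we have $D_0^{\otimes p}\cong\mathcal A^{\otimes p}\otimes E_*(T)(t)$. This algebra has exponent $p^{r-1}>1$, so $D_0$ has degree and exponent $p^r$.

Let $V\to T$ be the Severi--Brauer scheme of $\mathcal A^{\otimes p}$. It is smooth and geometrically integral over $E_*$. Put $E=E_*(V)$ and $M=M_*\otimes_{E_*}E$. Then $E(t)$ is the function field of $\SB(D_0^{\otimes p})$, and $B=(D_0)_{E(t)}$. Thus (1) follows from Theorem \ref{thm:karpenko}.

The values of $c$ are characters of $T_{M_*}$, so they take the value $1$ at the identity. The fibre of $\mathcal A$ at the identity is therefore split, and $V$ has an $E_*$-point $o$ above the identity. Let $x_{r+1},\dots,x_d\in E$ be regular parameters at $o$. Expansion at $o$ gives $G$-equivariant embeddings
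\[M\subset\Frac M_*[[x_{r+1},\dots,x_d]]\subset k((x_1))\cdots((x_d)).\]
The values of $c$ become power series in $x_{r+1},\dots,x_d$ with constant term $1$. This proves (2).
\end{proof}

We write $\alpha_l$ for the element $x_l\in M$ when $1\leq l\leq r$. Thus $M=E(\alpha_1,\dots,\alpha_r)$ and $\alpha_l^p\in E$.

\section{The transfer algebra}
Fix $n\geq2$ and put $N=rn$. Let $(M_i,E_i,G_i,c_i,\alpha_{il})$, for $1\leq i\leq n$, be copies of the data of Proposition \ref{prop:block}. The following notations will be used in the remaining sections.
\begin{itemize}
\item[-] $\bM=\Frac(M_1\otimes_k\cdots\otimes_kM_n)$. The tensor product is a domain because $k$ is algebraically closed.
\item[-] $\bG=G_1\times\cdots\times G_n=(\Z/p)^N$ and $\bE=\bM^{\bG}$. For $\lambda\in\Z^N$, the component of $\bar\lambda$ in $G_i$ is $\bar\lambda_i$.
\item[-] $\bc$ is the cocycle $\bc(\bar\lambda,\bar\mu)=\prod_ic_i(\bar\lambda_i,\bar\mu_i)$.
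\item[-] $R=R(\bM,\bc)$, with centre $O=\bE[t_1^{\pm1},\dots,t_N^{\pm1}]$.
\item[-] $D=D(\bM,\bc)$, with centre $L=\Frac O$.
\item[-] $Y=\{m\in\bM^\times\mid m^p\in\bE\}/\bE^\times$. By Kummer theory $Y=Y_1\times\cdots\times Y_n$, where $Y_i\cong(\Z/p)^r$ is generated by $\alpha_{i1},\dots,\alpha_{ir}$. We represent the elements of $Y$ by monomials in the $\alpha_{il}$.
\item[-] $\Gamma=\Z/n$. It permutes the indices $i$ cyclically, and so it acts on $\bM$, $\Z^N$ and $Y$. It acts on $R$ and $D$ by $\gamma(me_\lambda)=\gamma(m)e_{\gamma\lambda}$.
\end{itemize}

\begin{Def}
Put $F:=L^\Gamma$. The $F$-algebra $A:=D^\Gamma$ is called the \emph{transfer algebra}.
\end{Def}

\begin{theo}\label{thm:transfer}
The field $F$ is finitely generated over $k$, and $L/F$ is cyclic of degree $n$. The algebra $A$ is a central division $F$-algebra of degree $p^{rn}$ and exponent $p$. Moreover, $A_L=D$ is a tensor product of $n$ crossed products with group $(\Z/p)^r$.
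\end{theo}
\begin{proof}
The group $\Gamma$ acts faithfully on the finitely generated field $L$, and it acts semilinearly on $D$. By Galois descent $A_L=D$, so $A$ is a central division algebra of degree $p^N$. Let $B_i\subset D$ be generated by $L$, by $M_i$, and by the $e_\lambda$ with $\lambda$ in the $i$-th copy of $\Z^r$. Then $B_i$ is a scalar extension of $B$, we have $D=B_1\otimes_L\cdots\otimes_LB_n$, and $\Gamma$ permutes the factors. This means that $A$ is the corestriction of the algebra $B_1$, so $[A]=\cor_{L/F}[B_1]$ in $\Br(F)$, cf.\ \cite{Ri70}. Therefore $p[A]=0$.
\end{proof}

We now describe the degenerations of $R$ in which all blocks but one become totally ramified. It is convenient to allow the index $i=0$, with $M_0=E_0=k$ and $c_0=1$. Fix $0\leq i\leq n$. For a field $\kappa\supseteq k$ the map $\kappa\otimes_kk((x))\to\kappa((x))$ is injective. So Proposition \ref{prop:block}(2), applied to all blocks $j\neq i$, gives a $\bG$-equivariant embedding
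\[\bM\subset M_i((x_1))\cdots((x_q)).\]
Here $x_1,\dots,x_q\in\bM$ is the list of the variables of all blocks $j\neq i$. The group $G_i$ acts on the coefficients, and for $j\neq i$ the group $G_j$ rescales the variables $\alpha_{jl}$.
\begin{itemize}
\item[-] $v_i:\bM^\times\to\Z^q$ is the lexicographic valuation, and $\lt_i(m)\in M_i^\times x^{v_i(m)}$ is the leading term of $m$. The map $\lt_i$ is multiplicative and $\bG$-equivariant, and $\lt_i(\bc)=c_i$.
\item[-] $\Delta_i\subset\Z^q$ is the group of vectors whose coordinates at the variables $\alpha_{jl}$ are divisible by $p$. Thus $\lt_i(\bE^\times)=E_i^\times x^{\Delta_i}$.
\item[-] $R^{(i)}=\bigoplus_{\lambda\in\Z^N}M_i[x_1^{\pm1},\dots,x_q^{\pm1}]e_\lambda$, where $e_\lambda$ acts on the coefficients through $\bar\lambda$, and where $e_\lambda e_\mu=c_i(\bar\lambda_i,\bar\mu_i)e_{\lambda+\mu}$. This is a domain graded by $\Z^N\times\Z^q$, with component $M_i$ in degree zero.
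\item[-] $O^{(i)}\subset R^{(i)}$ is the central subring spanned over $E_i$ by the monomials $x^\delta t^\lambda$ with $\delta\in\Delta_i$.
\end{itemize}

\begin{remark}\label{rmk:components}
If $m\in\bM^\times$ represents $y\in Y$, then the class of $v_i(m)$ in $\Z^q/\Delta_i$ records exactly the components $y_j\in Y_j$ with $j\neq i$. In other words, $v_i$ induces an isomorphism $Y/Y_i\cong\Z^q/\Delta_i$, where $Y_0=1$.
\end{remark}

Let $\prec$ be a total order on the group $\Z^N$. The exponent of the lowest term defines a valuation $\nu_\prec$ on $D$, with $\gr D=R$ and residue field $\bM$. We write $C_\prec\subseteq\bM$ for the residue field of a division subring $C\supseteq L$. Applying $v_i$ to the coefficient of the lowest term refines $\nu_\prec$ to a valuation $\nu_{\prec,i}$, with
\[\gr D=R^{(i)},\qquad\gr L=O^{(i)}.\]
It is defectless, since $[R^{(i)}:O^{(i)}]=[M_i:E_i]\,[\Z^q:\Delta_i]\,p^N=p^{2N}$.

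\section{The local case and monomials}
In this section we fix $1\leq i\leq n$ and work with one valuation at a time. We identify $(M_i,E_i,G_i,c_i)$ with $(M,E,G,c)$. The two results below are the only places where the indecomposability of $B$ is used.

\begin{lem}\label{lem:monomial}
Let $u=mx^\delta e_\lambda\in R^{(i)}$ with $m\in M_i^\times$. If $u^p\in O^{(i)}$, then $\bar\lambda_i=0$.
\end{lem}
\begin{proof}
Suppose that $\sigma:=\bar\lambda_i\neq0$. Let $\lambda_i\in\Z^r$ be the $i$-th block of $\lambda$, and put $b=me_{\lambda_i}\in B$. Then $b^p=m't^{\lambda_i}$ for some $m'\in M^\times$. The same computation in $R^{(i)}$ gives $u^p=\epsilon m'x^{p\delta}t^\lambda$ with a root of unity $\epsilon$. By assumption $m'\in E$, so $b^p$ is central in $B$. Choose a monomial $\alpha$ in $\alpha_1,\dots,\alpha_r$ with $\sigma(\alpha)=\zeta\alpha$. Then $b\alpha=\zeta\alpha b$, so $\alpha$ and $b$ generate a symbol algebra of degree $p$ over the centre of $B$. Since $r\geq2$, the double centralizer theorem shows that $B$ is decomposable. This contradicts Proposition \ref{prop:block}.
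\end{proof}

\begin{theo}\label{thm:local}
Suppose that $D=C\otimes_LC'$, and let $\prec$ be a total order on $\Z^N$. Then one of the fields $C_\prec$, $C'_\prec$ contains $Y_i$, and the other contains no nontrivial element of $Y_i$.
\end{theo}

\begin{lem}\label{lem:localgraded}
Suppose that $R^{(i)}=S'\otimes_{O^{(i)}}S''$ for graded subalgebras $S'$ and $S''$ with centre $O^{(i)}$. Let $M',M''\subseteq M$ be their components of degree zero. Then $M'\cap M''=E$, and one of $M'$, $M''$ is equal to $M$.
\end{lem}
\begin{proof}
An element of $M'\cap M''$ is central in $S'$, so $M'\cap M''=E$.

Put $\Lambda=p\Z^N\times\Delta_i$, and identify it with the group of monomials $x^\delta t^\lambda$ of $O^{(i)}$. The group $H=(\Z^N\times\Z^q)/\Lambda$ is an elementary abelian $p$-group. It acts on $M$ through the surjection $\theta:H\to G$, $(\lambda,\delta)\mapsto\bar\lambda_i$. The nonzero homogeneous elements of $R^{(i)}$, taken modulo $\Lambda$, form an extension of $H$ by $M^\times$. By the definition of $R^{(i)}$, its class $\xi\in H^2(H,M^\times)$ satisfies
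\begin{equation}\label{eq:xi}
\xi\equiv\theta^*[c]\quad\text{modulo the image of }H^2(H,E^\times).
\end{equation}
In the same way, $S'$ defines a subgroup $H'\subseteq H$ and a class $\xi'\in H^2(H',M'^\times)$. The map $\theta':H'\to G':=\Gal(M'/E)$ is surjective, because an element of $M'$ fixed by $H'$ is central in $S'$. Choose a subgroup $J\subseteq H'$ which maps isomorphically onto $G'$, and let $\eta'\in H^2(G',M'^\times)$ correspond to $\xi'|_J$. Then $\xi'-\theta'^*\eta'$ restricts to zero on $J$. By Hilbert's Theorem 90 we have $H^1(J,M'^\times)=0$, so the inflation-restriction sequence shows that this class comes from $H^2(H'/J,E^\times)$. Hence
\begin{equation}\label{eq:xiprime}
\xi'\equiv\theta'^*\eta'\quad\text{modulo the image of }H^2(H',E^\times).
\end{equation}
We define $H''$, $\xi''$ and $\eta''$ from $S''$ in the same manner.

Since $S'$ and $S''$ generate $R^{(i)}$, the sum map $H'\times H''\to H$ is surjective. Since they commute, the pullback of $\xi$ along this map is the sum of the images of $\xi'$ and $\xi''$ in $H^2(H'\times H'',M^\times)$. For the same reason, $H''$ acts trivially on $M'$ and $H'$ acts trivially on $M''$. Choose a homomorphism $G\to H'\times H''$ which is a section of $H'\times H''\to G$, and pull back along it. From \eqref{eq:xi} and \eqref{eq:xiprime} we obtain
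\begin{equation}\label{eq:c}
[c]\equiv\Inf\eta'+\Inf\eta''\quad\text{in }H^2(G,M^\times),\text{ modulo the image of }H^2(G,E^\times).
\end{equation}

Assume that $M'\neq M$ and $M''\neq M$. As $r\geq2$ and $M'\cap M''=E$, Kummer theory provides intermediate fields $K'\supseteq M'$ and $K''\supseteq M''$, both different from $E$, with $M=K'\otimes_EK''$. By the universal coefficient theorem,
\[H^2(G,E(t)^\times)\cong\Ext(G,E(t)^\times)\oplus\Hom(\textstyle\bigwedge^2G,\mu_p).\]
The image of this group in $\Br(E(t))$ is therefore generated by the symbols $(\alpha_l^p,b)$ with $b\in E(t)^\times$; the second summand contributes the symbols $(\alpha_l^p,\alpha_{l'}^p)$. Each $\alpha_l$ is the product of a Kummer radical of $K'$ and a Kummer radical of $K''$. So each of these symbols is the sum of a class split by $K'(t)$ and a class split by $K''(t)$. By \eqref{eq:c}, the same is true of $[B]=[c]+[\tau]$. Thus $B$ is Brauer equivalent to $B'\otimes B''$, where $\deg B'=[K':E]$ and $\deg B''=[K'':E]$. Comparing degrees gives $B\cong B'\otimes B''$, which contradicts Proposition \ref{prop:block}.
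\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Apply Lemma \ref{lem:grtensor} to $\nu_{\prec,i}$, and then apply Lemma \ref{lem:localgraded} to $S'=\gr C$ and $S''=\gr C'$. The fields $M'$ and $M''$ are the residue fields of $C_\prec$ and $C'_\prec$ for $v_i$. After exchanging the factors if necessary, we have $M'=M_i$ and $M''=E_i$. In particular, $C'_\prec$ contains no nontrivial element of $Y_i$.

Write $C_\prec=\bE(Y')$ for a subgroup $Y'\subseteq Y$. By Remark \ref{rmk:components}, the ramification index of $v_i$ in $C_\prec/\bE$ is at least $[Y':Y'\cap Y_i]$. The residue degree is therefore at most $|Y'\cap Y_i|$. It equals $[M_i:E_i]=|Y_i|$, so $Y_i\subseteq Y'$.
\end{proof}

\section{The rigidity theorems}
For a primitive vector $\chi\in\Z^N$, put
\[R_\chi:=\bigoplus_{d\in\Z}\bM e_{d\chi}\subset R.\]
The automorphism $\bar\chi$ of $\bM$ has order $p$. So the centre of $R_\chi$ is $\bM^{\bar\chi}[t^{\pm\chi}]$, and the ring of fractions of $R_\chi$ is a division algebra of degree $p$.

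\subsection{Elements with central $p$-th power}
Let $f=\sum m_\lambda e_\lambda\in R$ be nonzero with $f^p\in O$. Its \emph{Newton polytope} is the convex hull in $\R^N$ of the exponents $\lambda$ with $m_\lambda\neq0$. If $g$ is the sum of the terms of $f$ on a face of this polytope, then $g^p$ is the sum of the terms of $f^p$ on the corresponding face, because $R$ is a graded domain. Hence $g^p\in O$.

Let $\lambda$ be a vertex. Then $(m_\lambda e_\lambda)^p\in O$, so $(\lt_i(m_\lambda)e_\lambda)^p\in O^{(i)}$ for every $i$. Lemma \ref{lem:monomial} gives $\lambda\in p\Z^N$, and it follows that $m_\lambda^p\in\bE$.

\begin{Def}
For a vertex $\lambda$, let $y(\lambda)=(y_1(\lambda),\dots,y_n(\lambda))\in Y$ be the class of $m_\lambda$. The \emph{type} of $f$ at $\lambda$ is the set
\[\type_\lambda(f):=\{j\mid y_j(\lambda)\neq1\}\subseteq\{1,\dots,n\}.\]
\end{Def}

\begin{theo}\label{thm:rigid1}
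Let $f\in R$ be nonzero with $f^p\in O$. Then $\type_\lambda(f)$ is the same for all vertices $\lambda$ of the Newton polytope of $f$. It is empty only if $f\in O$.
\end{theo}

\begin{lem}\label{lem:edge}
Let $\lambda$ and $\mu$ be the endpoints of an edge of the Newton polytope of $f$, and let $\chi$ be the primitive vector in the direction of $\mu-\lambda$. If $\bar\chi_i\neq0$, then $y_j(\lambda)=y_j(\mu)$ for all $j\neq i$.
\end{lem}
\begin{proof}
Divide the sum of the terms on the edge by the central monomial $e_\lambda$. We get an element
\begin{equation}\label{eq:edge}
g=\sum_{d=0}^{\ell}b_de_{d\chi}\in R_\chi,\qquad b_0=m_\lambda,\quad b_\ell=m_\mu,\quad g^p\in\bE[t^{\chi}].
\end{equation}
By Remark \ref{rmk:components}, we have to show that $v_i(b_0)\equiv v_i(b_\ell)$ modulo $\Delta_i$.

Consider the Newton polygon of $g$ for $v_i$. This is the lower convex hull of the points $(d,v_i(b_d))\in\Z\times\Z^q$ with $b_d\neq0$, and its slopes lie in the totally ordered vector space $\Q^q$. It runs from $(0,v_i(b_0))$ to $(\ell,v_i(b_\ell))$. So it suffices to prove that $\delta'\equiv\delta''$ modulo $\Delta_i$ whenever $(d',\delta')$ and $(d'',\delta'')$ are consecutive vertices.

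Let $\rho\in\Q^q$ be the slope of the segment between them. The rule $\sum a_de_{d\chi}\mapsto\min_d(v_i(a_d)-d\rho)$ is a valuation on $R_\chi$. Define the initial form of $\sum a_de_{d\chi}$ as the element $\sum\lt_i(a_d)e_{d\chi}$ of $R^{(i)}$, where the sum is taken over the indices $d$ which attain the minimum. Initial forms are multiplicative, since $R^{(i)}$ is a domain. Let $h$ be the initial form of $g$. Its terms correspond to the points $(d,v_i(b_d))$ on the segment, and $h^p\in O^{(i)}$ by \eqref{eq:edge}. The $p$-th powers of the two extreme terms of $h$ are the extreme terms of $h^p$, so they lie in $O^{(i)}$. Lemma \ref{lem:monomial} gives $d'\bar\chi_i=d''\bar\chi_i=0$. Since $\bar\chi_i\neq0$, both $d'$ and $d''$ are divisible by $p$.

Write $(d''-d',\delta''-\delta')=a\,(d_0,\delta_0)$, where $a$ is a positive integer and $(d_0,\delta_0)$ is primitive in $\Z\times\Z^q$. There are two cases.

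Suppose that $p\nmid d_0$. Then $p\mid a$, and so $\delta''-\delta'\in p\Z^q\subseteq\Delta_i$.

Suppose that $p\mid d_0$. Then every lattice point on the segment has first coordinate divisible by $p$. Hence $h$ lies in the commutative ring $M_i[x^{\pm1},t^{\pm1}]$. The group $\bG$ acts on this ring, fixing the variables $t$, and the ring of invariants is $O^{(i)}$. Since $h^p$ is invariant, $\bG$ acts on $h$ through a character. Every character of $\bG$ is afforded by a monomial in the $\alpha_{jl}$, $1\leq j\leq n$, and these monomials are homogeneous units. Thus $h$ is such a monomial times an element of $O^{(i)}$. Therefore the $x$-exponents of all terms of $h$ are congruent modulo $\Delta_i$. In particular, $\delta'\equiv\delta''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid1}]
The vertices and edges of a polytope form a connected graph. So it is enough to consider an edge with endpoints $\lambda,\mu$ and primitive direction $\chi$, and to show that $y_j(\lambda)=1$ implies $y_j(\mu)=1$. If $\bar\chi_i\neq0$ for some $i\neq j$, this is Lemma \ref{lem:edge}.

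Otherwise $\bar\chi\in G_j$, and the equality $y_j(\lambda)=1$ shows that $\bar\chi$ fixes $m_\lambda$. Thus the lowest term of the element $g$ in \eqref{eq:edge} is central in $R_\chi$. By Lemma \ref{lem:lowest}, $g$ lies in the commutative ring $\bM[t^\chi]$. Since $g^p\in\bE[t^\chi]$, the group $\bG$ acts on $g$ through a character, and so it acts on all coefficients of $g$ through this character. Hence $y(\lambda)=y(\mu)$.

Finally, suppose that the type is empty. Then the lowest term of $f$ for any total order on $\Z^N$ lies in $O$, and $f\in O$ by Lemma \ref{lem:lowest}.
\end{proof}

\subsection{Tensor factors}
Let $W$ be the set of $w\in\Hom(\Z^N,\R)$ whose kernel has rank at most one. It is the complement of countably many linear subspaces of codimension two, so it is path connected. We say that a total order $\prec$ \emph{refines} $w$ if $w(\lambda)>0$ implies $0\prec\lambda$. Every $w$ has a refinement. A total order is called \emph{admissible} if it refines some $w\in W$. The group $\Gamma$ permutes the admissible orders.

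\begin{theo}\label{thm:rigid2}
Suppose that $D=C\otimes_LC'$. Then the set
\[I(C):=\{i\mid Y_i\subset C_\prec\}\subseteq\{1,\dots,n\}\]
does not depend on the admissible order $\prec$. The sets $I(C)$ and $I(C')$ are complementary, and $\deg C=p^{r|I(C)|}$.
\end{theo}
\begin{proof}
Each $w\in W$ defines a real valuation $\nu_w$ on $D$, given on $R$ by
\[\nu_w\Big(\sum m_\lambda e_\lambda\Big)=\min\{w(\lambda)\mid m_\lambda\neq0\}.\]
For fixed $b\in D^\times$, the function $w\mapsto\nu_w(b)$ is continuous. Fix $i$, and put
\[U:=\{w\in W\mid\nu_w(b-\alpha)>0\text{ for some }b\in C\text{ and some nontrivial }\alpha\in Y_i\}.\]
Define $U'$ in the same way from $C'$. Both sets are open in $W$. If $w\in U$ and $\prec$ refines $w$, then $C_\prec$ contains a nontrivial element of $Y_i$. By Theorem \ref{thm:local}, $C_\prec$ then contains $Y_i$, and $C'_\prec$ contains no nontrivial element of $Y_i$. In particular, $U\cap U'=\emptyset$.

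We claim that $U\cup U'=W$. Let $w\in W$ and let $\prec$ refine $w$. By Theorem \ref{thm:local} we may assume that $Y_i\subset C_\prec$, and we will show that $w\in U$. This is clear if $w$ is injective. Otherwise $\ker w=\Z\chi$ with $\chi$ primitive. The residue division ring $D_w$ of $\nu_w$ is then the ring of fractions of $R_\chi$. It has degree $p$ over its centre $Z=\bM^{\bar\chi}(t^\chi)$. Let $C_w\subseteq D_w$ be the residue division ring of $C$. It contains $\bE(t^\chi)$, so by Galois theory
\[C_w\cap Z=\bE(Y'')(t^\chi)\]
for a subgroup $Y''\subseteq Y$. The valuation $\nu_\prec$ induces a valuation on $D_w$. For this valuation, $C_w$ has residue field $C_\prec$ and $C_w\cap Z$ has residue field $\bE(Y'')$.

Lift a primitive element of $C_\prec/\bE$ to an element $b\in C_w$, and let $P$ be the field $(C_w\cap Z)(b)$. The compositum $PZ$ is a commutative subfield of $D_w$, so $[PZ:Z]\leq p$. Moreover $P\cap Z=C_w\cap Z$, and $Z$ is Galois over this field. Hence $[P:C_w\cap Z]\leq p$. Passing to residue fields gives $[C_\prec:\bE(Y'')]\leq p$. Since $Y_i\subset C_\prec$ and $|Y_i|\geq p^2$, the group $Y''\cap Y_i$ is nontrivial. Thus $C_w$ contains a nontrivial element of $Y_i$, which means that $w\in U$. This proves the claim.

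Since $W$ is connected, one of $U$, $U'$ is all of $W$. Therefore $I(C)$ does not depend on $\prec$, and $I(C')$ is its complement. By Lemma \ref{lem:grtensor} for $\nu_\prec$, the ring of fractions of $\gr C$ is a central division algebra over $\bE(t)$ of the same degree as $C$. It contains the field $C_\prec(t)$, so $\deg C\geq p^{r|I(C)|}$. Likewise $\deg C'\geq p^{r|I(C')|}$. The product of the two degrees is $p^{rn}$, so both inequalities are equalities.
\end{proof}

\section{Some applications}

\subsection{Galois subfields}

\begin{theo}\label{thm:galois}
Let $P\subset A$ be a subfield which is Galois over $F$. Then $\Gal(P/F)\cong(\Z/p)^s$ for some $s\leq r$. In particular, $A$ is not a crossed product.
\end{theo}

The first step is Amitsur's argument \cite{Am72} with a totally ramified valuation.

\begin{lem}\label{lem:elementary}
Under the hypothesis of Theorem \ref{thm:galois}, the group $\Gal(P/F)$ is an elementary abelian $p$-group.
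\end{lem}
\begin{proof}
The subring $P_L=P\otimes_FL$ of the division algebra $D$ is a field, and it is Galois over $L$ with the same group. Consider a valuation $\nu_{\prec,0}$ on $D$. The homogeneous components of $\gr D=R^{(0)}$ are one-dimensional over $k$, and the $p$-th power of every homogeneous element lies in $O^{(0)}=\gr L$. Hence each element of $\Gal(P_L/L)$ multiplies each homogeneous element of $\gr P_L$ by a $p$-th root of unity. By Lemma \ref{lem:faithful}, the Galois group embeds in a product of copies of $\mu_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
By Lemma \ref{lem:elementary}, $\Gal(P/F)\cong(\Z/p)^s$ for some $s$. By Kummer theory, the group
\[X:=\{f\in P^\times\mid f^p\in F\}/F^\times\]
has order $p^s$. Every element of $D$ has a denominator in $O$, and the product of the $\Gamma$-conjugates of this denominator lies in $O\cap F$. So every class in $X$ has a representative $f\in R$. It is fixed by $\Gamma$, and $f^p\in R\cap L=O$.

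The group $\Gamma$ permutes the vertices of the Newton polytope of $f$, and $\type_{\gamma\lambda}(f)=\gamma(\type_\lambda(f))$ for $\gamma\in\Gamma$. By Theorem \ref{thm:rigid1}, the type of $f$ is a $\Gamma$-stable subset of $\{1,\dots,n\}$. It is therefore empty or the whole set. If it is empty, then $f\in O^\Gamma\subset F$.

Fix a total order $\prec$ on $\Z^N$. Send the class of $f$ to $y_1(\lambda)\in Y_1$, where $\lambda$ is the lowest exponent of $f$. The lowest term of $f$ has the form $mt^{\mu}$, and the lowest terms of elements of $O$ have coefficients in $\bE$. So this is a well-defined homomorphism $X\to Y_1$. If the class of $f$ lies in the kernel, then the type of $f$ does not contain $1$. Hence the type is empty and $f\in F$. Thus $X$ embeds in $Y_1$, and $s\leq r$. Since $\deg A=p^{rn}>p^r$, no maximal subfield of $A$ is Galois over $F$.
\end{proof}

\begin{remark}
The bound is attained. The elements $\alpha_{1l}\alpha_{2l}\cdots\alpha_{nl}$, for $1\leq l\leq r$, lie in $A$ and generate a Galois extension of $F$ with group $(\Z/p)^r$.
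\end{remark}

\begin{theo}\label{thm:alldegrees}
Let $m\geq4$ if $p$ is odd, and let $m\geq6$ if $p=2$. Then, over some finitely generated extension of $k$, there is a central division algebra of degree $p^m$ and exponent $p$ which is not a crossed product.
\end{theo}
\begin{proof}
Take $r=\lfloor m/2\rfloor$ and $n=2$. If $m$ is even, the transfer algebra $A$ has the required properties by Theorems \ref{thm:transfer} and \ref{thm:galois}.

Let $m=2r+1$. Put $F'=F(s_1,s_2)$ with indeterminates $s_1,s_2$, and let $A'$ be the tensor product of $A_{F'}$ and the symbol algebra $(s_1,s_2)$ of degree $p$. This is the ring of fractions of the domain generated over $A$ by elements $z_1,z_2$ which commute with $A$ and satisfy $z_2z_1=\zeta z_1z_2$, where $z_j^p=s_j$. So $A'$ is a division algebra of degree $p^m$ and exponent $p$. The lexicographic valuation in $z_1,z_2$ is defectless, with residue division ring $A$ and ramification index $p^2$ over $F'$. Let $P\subset A'$ be a subfield which is Galois over $F'$. Its residue field $\bar P\subset A$ is normal over $F$, and it is separable because its degree is a power of $p$. By Theorem \ref{thm:galois},
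\[[P:F']=[\gr P:\gr F']\leq p^2\,[\bar P:F]\leq p^{r+2}<p^{2r+1}.\]
Therefore $P$ is not a maximal subfield.
\end{proof}

\subsection{Indecomposability}

\begin{theo}\label{thm:indec}
The transfer algebra $A$ is indecomposable.
\end{theo}
\begin{proof}
Suppose that $A=A_1\otimes_FA_2$, and put $C=(A_1)_L$ and $C'=(A_2)_L$. Then $D=C\otimes_LC'$, and $C$ is stable under $\Gamma$. An element $\gamma\in\Gamma$ carries an admissible order $\prec$ to an admissible order $\prec'$. It carries $C_\prec$ to $C_{\prec'}$ and $Y_i$ to $Y_{\gamma(i)}$. By Theorem \ref{thm:rigid2}, the set $I(C)$ is $\Gamma$-stable. So it is empty or the whole set, and $\deg A_1$ is $1$ or $p^{rn}$.
\end{proof}

\begin{Coro}\label{cor:chow}
If $n$ is prime to $p$, then $A$ is an indecomposable division algebra of exponent $p$ for which $\CH^2(\SB(A))$ is torsion free.
\end{Coro}
\begin{proof}
The algebra $A$ has a splitting field of $p$-power degree, so the torsion subgroup of $\CH^2(\SB(A))$ is $p$-primary. Since $[L:F]=n$ is prime to $p$, this subgroup injects into $\CH^2(\SB(A_L))$. The latter group is torsion free by Theorem \ref{thm:transfer} and Theorem \ref{thm:karpenko}(2).
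\end{proof}

\end{document}
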